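\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{mainthm}{Theorem}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{rema}[theo]{Remark}
\newtheorem{defi}[theo]{Definition}
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbb R}
\newcommand{\bC}{\mathbb C}
\newcommand{\bH}{\mathbb H}
\newcommand{\bK}{\mathbb K}
\newcommand{\CC}{\mathbf C}
\newcommand{\EE}{\mathbf E}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cV}{\mathcal V}
\newcommand{\sA}{\mathsf A}
\newcommand{\sB}{\mathsf B}
\newcommand{\sI}{\mathsf I}
\newcommand{\sV}{\mathsf V}
\newcommand{\II}{\mathrm{II}}
\newcommand{\bi}{\mathbf i}
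\DeclareMathOperator{\Cos}{Cos}
\DeclareMathOperator{\Sin}{Sin}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\Val}{Val}
\DeclareMathOperator{\Kl}{Kl}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\codim}{codim}

\begin{document}

\title[Kinematic formulas on quaternionic spaces]
{Cosine transforms and kinematic formulas on quaternionic space forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a Euclidean space or a Riemannian symmetric space of rank
one. The kinematic formulas of $M$ express the mean curvature measures
of the intersection of two randomly placed sets through those of the
two sets. We collect all invariant curvature measures in one double
form and prove that a cosine transform turns the kinematic formulas
into exterior multiplication. The formula of top degree is given by
the logarithmic derivative of the spectral symbol. Over
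$\bK=\bR,\bC,\bH$ we compute the transform in an explicit orthonormal
basis. This gives all local kinematic formulas of the quaternionic
projective, hyperbolic and affine spaces in every dimension. As an
application we find generators and relations for the algebra of
$Sp(n)$-invariant valuations.
\end{abstract}

\maketitle

\section{Introduction}

The cosine and sine transforms on the Grassmannians over
$\bK=\bR,\bC,\bH$ were diagonalized by G.~Zhang \cite{Z}, who extended
the work of Alesker and Bernstein \cite{AB}. Their kernels come from
integral geometry. Let $M=\bar G/G$ be a connected Riemannian manifold
of dimension $N\ge2$, where $\bar G$ is a closed group of isometries
acting transitively on the unit tangent vectors. We assume that the
isotropy group $G$, acting on $V=T_oM$, contains $-I$. This holds for
the full isometry group of every rank one symmetric space, and for
$\bK^n$ with $G=U(n,\bK)=O(n),U(n),Sp(n)$. If $X,Y\subset M$ are
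submanifolds of complementary dimensions, the integral over $\bar G$
of the number of points of $X\cap gY$ is the integral over $X\times Y$
of
\begin{equation}\label{meansine}
\int_G|\Sin(E,gF)|\,dg,
\end{equation}
where $E$ and $F$ are the normal spaces, moved to $V$. For
$\bK$-linear subspaces this is one of the Beta integrals in \cite{Z}.
Normal spaces, however, are arbitrary real subspaces.

The evaluation of \eqref{meansine} is the simplest case of the
kinematic problem. Let $\{\Phi_\alpha\}$ span the invariant curvature
measures of $M$. Fu \cite{Fu1} proved that there are constants such
that
\begin{equation}\label{kin}
\int_{\bar G}\Phi_\gamma(K\cap gL,U\cap gU')\,dg
=\sum_{\alpha,\beta}c^\gamma_{\alpha\beta}\,
\Phi_\alpha(K,U)\,\Phi_\beta(L,U')
\end{equation}
for sufficiently regular compact sets $K,L$ and Borel sets $U,U'$. The
problem is to find the constants. For real space forms this is the work
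of Blaschke, Santal\'o, Chern and Federer. For complex space forms it
was done by Bernig and Fu \cite{BF2} and by Bernig, Fu and Solanes
\cite{BFS}, starting from Fu's description \cite{Fu2} of the algebra of
$U(n)$-invariant valuations. Over the quaternions Bernig \cite{B1}
computed the dimensions of the spaces of invariant valuations, and
Bernig and Solanes \cite{BS} found the global formulas of the flat
plane $\bH^2$ for $Sp(2)Sp(1)$. To our knowledge the problem has
remained open for $\bH^n$, $n\ge3$, and for the projective and
hyperbolic spaces $\bH P^n$, $\bH H^n$, $n\ge2$. We solve it here for
all $n$.

Let $\Lambda$ be the exterior algebra of $V\oplus V$, and let $H$ be
the stabilizer in $G$ of a unit vector. In Definition \ref{defC} we
attach to $(K,U)$ elements $\CC_k(K,U)\in\Lambda^H$, $0\le k\le N$,
whose coordinates are the invariant curvature measures. An even element
of $\Lambda^H$ extends to an equivariant function on the unit sphere,
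and we denote by $\Pi_j$ the projection to spherical harmonics of
degree $2j$. With $(x)_j=x(x+1)\cdots(x+j-1)$ and
$\sigma_s=2\pi^{s/2}/\Gamma(s/2)$, put
\begin{equation}\label{FH}
\cF_s=\sum_j(-1)^j\frac{(\frac s2)_j}{(\frac{N-s}2)_j}\,\Pi_j,
\qquad
\cH_s=\sum_j\sum_{i=0}^{j-1}
\Big(\frac1{s+2i}+\frac1{N-s+2i}\Big)\Pi_j .
\end{equation}
The eigenvalues of $\cF_s$ are the normalized spectral symbols of the
real rank one cosine transform \cite[Theorem 4.3]{Z}, continued to the
exponent $2\nu=-s$. For $0<s<N$ we have $\cF_s^{-1}=\cF_{N-s}$ and
$\cH_s=\cF_{N-s}\frac d{ds}\cF_s$. Our first result is proved in
Section 3.

\begin{mainthm}\label{T1}
Let $\EE_k=\frac{\sigma_{N-k}}{\sigma_N}\cF_k\CC_k$ for $0\le k<N$, and
let $K,L\subset M$ be compact submanifolds with corners. Then for
$0\le m<N$
\begin{equation}\label{low}
\int_{\bar G}\EE_m(K\cap gL,U\cap gU')\,dg
=\sum_{k+l=m}\EE_k(K,U)\wedge\EE_l(L,U'),
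\end{equation}
and, writing $\CC_k=\CC_k(K,U)$ and $\CC'_k=\CC_k(L,U')$,
\begin{equation}\label{top}
\begin{split}
\int_{\bar G}\CC_N(K\cap gL,U\cap gU')\,dg
&=\CC_0\CC'_N+\CC_N\CC'_0\\
&\quad-\sum_{k=1}^{N-1}\frac{\sigma_k\sigma_{N-k}}{\sigma_N}\,
(\cH_k\CC_k)\wedge\CC'_{N-k}.
\end{split}
\end{equation}
\end{mainthm}

For the classical groups every term can be written down. Let $J$ be the
space of skew-Hermitian $2\times2$ matrices over $\bK$, and let
$\cP=\bigoplus_\mu\cP_\mu$ be the Hua--Schmid decomposition of its
symmetric algebra.

\begin{mainthm}\label{T2}
Let $G=U(n,\bK)$ and $a=\dim_\bR\bK$.
\begin{enumerate}
\item The algebra $\Lambda^H$ is
$\Lambda(\bK^2)\otimes\big(\cP/\bigoplus_{\mu_1\ge n}\cP_\mu\big)$. Its
inner product on $\cP_\mu$ is the Fischer inner product multiplied by
$\prod_{(i,j)\in\mu}\big(n-j+\frac2a(i-1)\big)$.
\item There are an explicit grading of the even part of
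$\Lambda(\bK^2)\otimes\cP$ by $i=0,\dots,a$ and a contraction operator
$\Delta$, both independent of $n$, such that in degree $i$
$$
\cF_s=\frac1{(\frac{N-s}2)_i}\sum_{l=0}^i
\frac{(-1)^{i-l}(\frac s2)_{i-l}}{4^l\,l!}\,\Delta^l .
$$
\end{enumerate}
\end{mainthm}

See Propositions \ref{inv} and \ref{expl}. The constants in \eqref{kin}
for $\bH^n$, $\bH P^n$ and $\bH H^n$ follow in Corollary \ref{const}.
They are finite sums, with no integral left to evaluate and no matrix
left to invert.

Let $\Val^G$ be the algebra of continuous, translation invariant and
$G$-invariant valuations on convex bodies, with the Alesker product
\cite{A}. We obtain the quaternionic counterpart of Fu's theorem (see
Theorems \ref{rel} and \ref{free}).

\begin{mainthm}\label{T3}
There is a graded algebra $\sV$ of $\mathfrak{osp}(1|2)$-invariants such
that $\Val^{Sp(n)}$ is, for every $n$, the quotient of $\sV$ by an
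explicit ideal. The algebra $\sV$ is a free module of rank $16$ over a
polynomial ring with one variable of degree $1$ and six of degree $2$.
It is generated by these variables, seven elements of degree $3$ and
seven of degree $4$.
\end{mainthm}

We comment on the origin of the method. Nijenhuis \cite{N} noticed that
the classical kinematic formula becomes a product of polynomials after
a renormalization; $\cF_k$ plays the role of that renormalization.
Adding normal cones at an intersection is the principle of translative
integral geometry \cite{SW}, and the integration over $\bar G$ is that
of Howard \cite{Hd}. Curvature measures are written as Gaussian
integrals of double forms in \cite{AT}. For valuations, Bernig and Fu
\cite{BF1} showed that Alesker's Fourier transform takes the product to
a convolution given by a wedge product of forms, and Faifman and
Wannerer \cite{FW} identified Alesker's transform with the Euclidean
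one. Wedge products were used for local additive formulas by Wannerer
\cite{W}, and for the flat octonionic plane by Kotrbat\'y and Wannerer
\cite{KW}. What we add is that the Euclidean Fourier transform also
handles the local intersection formulas, including those of top degree,
and that it can be computed in closed form on the invariants. For other
transitive groups see \cite{B2,SoW}. Theorem \ref{T1} covers the
octonionic projective and hyperbolic planes too, but we do not work out
$\Lambda^H$ for them.

\section{Double forms and curvature measures}

\subsection{Cosine and sine in terms of double forms}
Let $\Lambda=\Lambda(V\otimes\bR^2)$ with its natural inner product. We
usually omit the sign $\wedge$. For $v\in V$ let $v',v''$ be its two
copies, and put $[v]=v'v''$. These elements commute, and $[v]^2=0$. For
a subspace $E$ with orthonormal basis $v_1,\dots,v_k$ put
$[E]=[v_1]\cdots[v_k]$. For a quadratic form
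$q=\sum\kappa_i(\cdot,v_i)^2$ put $[q]=\sum\kappa_i[v_i]$, which is
linear in $q$. The cosine and sine of \cite{AB,Z} are given by
\begin{equation}\label{cossin}
([E],[F])=|\Cos(E,F)|^2,\qquad [E][F]=|\Sin(E,F)|^2\,[E+F],
\end{equation}
where $\dim E=\dim F$ in the first formula. The elements $[E]$ span the
subalgebra of $SL_2(\bR)$-invariants of $\Lambda$, by the first
fundamental theorem of invariant theory \cite[Theorem 2]{Ho}.

Let $S$ be the unit sphere of $V$; it has area $\sigma_N$. Fix $e\in S$
with stabilizer $H$. Let $\cD$ be the even part of $\Lambda^H$, and let
$\cB_k\subset\cD$ consist of the $H$-invariant linear combinations of
the $[E]$ with $E\subset e^\perp$, $\dim E=k$. For $p\in\cD$ define
$$
\tilde p(ge)=gp\quad(g\in G),\qquad
p^{(s)}(\xi)=|\xi|^s\,\tilde p(\xi/|\xi|)\quad(\xi\in V\setminus0).
$$
The function $\tilde p$ is even because $-I\in G$. The Laplacian of $S$
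preserves the finite dimensional space of all $\tilde p$. Hence
$p=\sum_j\Pi_jp$ is a finite sum, where $(\Pi_jp)^{(2j)}$ is a harmonic
polynomial. This defines the operators \eqref{FH} on $\cD$.

\subsection{The curvature forms of a polyhedron}
By a polyhedron $K\subset M$ we mean a compact smooth submanifold with
corners, of any dimension. Thus $K$ is given locally by
$x_1=\dots=x_i=0$, $x_{i+1},\dots,x_j\le0$ in suitable coordinates. It
is the disjoint union of finitely many open faces $X$. For $x\in X$ let
$E_x$ be the normal space of $X$ and $C_x\subset E_x$ the outer normal
cone of $K$. For $\xi\in E_x$ let $\II_\xi(v)=-(\xi,\nabla_vv)$ be the
second fundamental form on $T_xX$.

Let $G_x$ be the set of maps $h:T_xM\to V$ induced by elements of
$\bar G$, with its invariant probability measure. For a unit vector
$u\in T_xM$ and $\omega\in\Lambda(T_xM\otimes\bR^2)$, let
$\Av_u\omega\in\Lambda^H$ be the mean of $h\omega$ over the $h\in G_x$
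with $hu=e$.

\begin{defi}\label{defC}
For a Borel set $U\subset M$ put $\CC_0(K,U)=\vol_N(K\cap U)$, and for
$1\le k\le N$
$$
\CC_k(K,U)=\frac1{\sigma_k}\sum_{j=1}^k\ \sum_{\codim X=j}\int_{X\cap U}
\int_{u\in C_x,\,|u|=1}
\Av_u\Big([E_x]\frac{[\II_u]^{k-j}}{(k-j)!}\Big)\,du\,dx .
$$
\end{defi}

Since $u\in E_x$, we have $\CC_k\in[e]\cB_{k-1}$. For $p\in\cD$ the
number $(p,\Av_u\omega)$ equals $(p,h\omega)$ for any $h$ with $hu=e$,
so no averaging is needed to compute a coordinate $(p,\CC_k)$.

These coordinates span the invariant curvature measures in the sense of
\cite{Fu1,BFS}, which are the volume and the integrals of invariant
$(N-1)$-forms over the normal cycle. Indeed, a tangent space of the
normal cycle at $(x,u)$ has the multivector
$\prod_i(a_iv_i'+b_iv_i'')$, with $\{v_i\}$ an orthonormal basis of
$u^\perp$. Here $(a_i,b_i)=(1,\kappa_i)$ for the principal directions
of $\II_u$, and $(a_i,b_i)=(0,1)$ for $v_i\in E_x$. The Hodge star in
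the first copy of $u^\perp$, with a sign depending only on the degree,
is a linear isomorphism taking this multivector to
$\prod_i(a_i+b_i[v_i])=[E_x\cap u^\perp]\exp[\II_u]$.

For a subspace $E\subset V$ of dimension $k\ge1$ we write
$$
\langle E\rangle=\frac1{\sigma_k}\int_{S\cap E}\Av_u[E]\,du .
$$
If $M=V$, $K$ is a unit cube in $E^\perp$ and $U$ is its relative
interior, then $\CC_k(K,U)=\langle E\rangle$ and the other $\CC_l(K,U)$
vanish.

\section{The kinematic formulas}

\subsection{Intersection as convolution}
The group $\bar G$ is unimodular. We normalize $dg$ so that
$\{g:go\in U\}$ has measure $\vol_N(U)$. Define a $\Lambda$-valued
measure $T=T(K,U)$ on $V$ by
$$
\int\varphi\,dT=\sum_X\int_{X\cap U}\int_{G_x}\int_{C_x}
\varphi(h\xi)\,h\big([E_x]\exp[\II_\xi]\big)\,d\xi\,dh\,dx,
$$
and let $T_k$ be its component in $\Lambda^{2k}$. For a fixed unit
vector $u$ the point $hu$ is uniformly distributed on $S$. So polar
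coordinates in $C_x$ give
\begin{equation}\label{density}
T_0=\CC_0\,\delta_0,\qquad
dT_k=\frac{\sigma_k}{\sigma_N}\,\CC_k^{(k-N)}(\xi)\,d\xi\quad(k\ge1).
\end{equation}

We will use the following estimate. If $s,s'>0$, $s+s'\le N$ and
$\varphi$ is a Schwartz function, then
\begin{equation}\label{conv}
\iint|\varphi(\xi+\eta)|\,\sin^2\angle(\xi,\eta)\,
|\xi|^{s-N}|\eta|^{s'-N}\,d\xi\,d\eta<\infty .
\end{equation}
Indeed $\sin\angle(\xi,\eta)\le|\xi+\eta|/|\xi|$. Hence the integral
over $\xi+\eta=\zeta$ converges for $\zeta\ne0$, and by homogeneity it
is a constant times $|\varphi(\zeta)||\zeta|^{s+s'-N}$. If $s+s'<N$ the
same holds without the sine.

\begin{lemm}\label{convolution}
Let $T=T(K,U)$ and $T'=T(L,U')$. For almost every $g$ the set
$K\cap gL$ is a polyhedron, the functions
$g\mapsto\CC_m(K\cap gL,U\cap gU')$ are integrable, and for every
Schwartz function $\varphi$
$$
\int_{\bar G}\int\varphi\,dT(K\cap gL,U\cap gU')\,dg
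=\iint\varphi(\xi+\eta)\,dT(\xi)\wedge dT'(\eta).
$$
\end{lemm}

\begin{proof}
By Sard's theorem, for almost every $g$ each face $X$ of $K$ is
transversal to $gY$ for each face $Y$ of $L$. Then $K\cap gL$ is a
polyhedron whose faces are the components of the sets $X\cap gY$.

Consider a point of $X\cap gY$. Let $E,C,\II$ and $E',C',\II'$ be the
data of $K$ and of $gL$ there. The intersection has normal space
$E\oplus E'$ and normal cone $C+C'$. Its second fundamental form
$\II^\cap_{\xi+\eta}$, for $\xi\in E$ and $\eta\in E'$, is the
restriction of $\II_\xi+\II'_\eta$ to $(E+E')^\perp$, since a curve in
$X\cap gY$ lies in both faces. Multiplication by $[E+E']$ kills every
term containing a vector of $E+E'$. Therefore \eqref{cossin} gives
$$
[E]\exp[\II_\xi]\wedge[E']\exp[\II'_\eta]
=|\Sin(E,E')|^2\,[E+E']\exp[\II^\cap_{\xi+\eta}].
$$
The Lebesgue measure of $E\oplus E'$ is $|\Sin(E,E')|\,d\xi\,d\eta$,
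which accounts for one of the two sines. The other comes from the
coarea formula on $\bar G$ \cite[Sections 2 and 3]{Hd}: for a Borel
function $f\ge0$,
\begin{equation}\label{coarea}
\int_{\bar G}\int_{X\cap gY}f(g,x)\,dx\,dg
=\int_X\int_Y\int_{gy=x}f(g,x)\,|\Sin(E_x,gE_y)|\,dg\,dy\,dx,
\end{equation}
with the invariant probability measure in the inner integral on the
right. If $h\in G_x$ and $g$ with $gy=x$ are uniformly distributed,
then $(h,h')=(h,hg)$ is uniformly distributed on $G_x\times G_y$. Thus
the pair $X,Y$ contributes to the left side of the lemma the integral
of
$$
\varphi(h\xi+h'\eta)\;h\big([E_x]\exp[\II_\xi]\big)\wedge
h'\big([E_y]\exp[\II_\eta]\big)
$$
over $x\in X\cap U$, $y\in Y\cap U'$, $h\in G_x$, $h'\in G_y$,
$\xi\in C_x$ and $\eta\in C_y$. Summing over $X,Y$ gives the right
side.

It remains to check absolute convergence, which also gives the asserted
integrability. This is clear if one of the faces has codimension $0$.
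Otherwise consider the terms of degrees $2k$ and $2l$ in the two
factors, where $k,l\ge1$ and $k+l\le N$. They are divisible by $[h\xi]$
and $[h'\eta]$ respectively, so their product contains the factor
$\sin^2\angle(h\xi,h'\eta)$. The faces have finite volume and bounded
second fundamental forms. Hence the integral of the norm is at most a
constant times \eqref{conv} with $s=k$, $s'=l$.
\end{proof}

\subsection{Spectral symbols and the proof of Theorem \ref{T1}}
We use the Fourier transform
$\hat\psi(y)=\int\psi(\xi)e^{-2\pi i(\xi,y)}d\xi$ and the identities
\begin{equation}\label{sigma}
\int_0^\infty r^{s-1}e^{-\pi r^2}dr=\frac1{\sigma_s},\qquad
\sigma_{s+2j}=\frac{\pi^j\sigma_s}{(\frac s2)_j},\qquad
\lim_{s\to0}\frac{\sigma_s}s=1 .
\end{equation}
The next lemma is Bochner's classical formula. We recall the proof
because it is used again in Section 4.

\begin{lemm}\label{bochner}
Let $p,p'\in\cD$. For $0<s<N$ the Fourier transform of $p^{(s-N)}$ is
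$\frac{\sigma_{N-s}}{\sigma_s}(\cF_sp)^{(-s)}$. If also $s'>0$ and
$s+s'<N$, the Fourier transform of $p^{(s-N)}*p'^{(s'-N)}$ is the
product of the two transforms.
\end{lemm}

\begin{proof}
We may assume $p=\Pi_jp$. Then $\psi=p^{(2j)}e^{-\pi|\xi|^2}$ satisfies
Hecke's identity $\hat\psi=(-1)^j\psi$, and
\begin{equation}\label{mellin}
p^{(s-N)}(\xi)=\sigma_{N-s+2j}\int_0^\infty\psi(r\xi)\,r^{N-s-1}dr .
\end{equation}
Transforming under the integral gives
$(-1)^j\sigma_{N-s+2j}\,\sigma_{s+2j}^{-1}\,p^{(-s)}$, which is the
first claim by \eqref{sigma}. The second claim holds for the Schwartz
functions in \eqref{mellin}. It passes to their superpositions by
Fubini's theorem, using \eqref{conv} without the sine and the local
integrability of $|y|^{-s-s'}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
By \eqref{density} and Lemma \ref{bochner},
\begin{equation}\label{That}
\widehat{T_k}=\EE_k^{(-k)},\qquad 0\le k<N .
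\end{equation}
So \eqref{low} is the Fourier transform of the component of degree $2m$
in Lemma \ref{convolution}.

For \eqref{top} take $\varphi=e^{-\pi|\xi|^2}$ in that lemma. The space
$\Lambda^{2N}=\bR[V]$ is fixed by $G$, so $\int\varphi\,dT_N=\CC_N$.
The terms with $k=0$ and $k=N$ give $\CC_0\CC_N'+\CC_N\CC_0'$. Let
$k,l\ge1$ with $k+l=N$, and put $p=\CC_k$, $p'=\CC'_l$. The
corresponding term is $\sigma_k\sigma_l\sigma_N^{-2}I(k)$, where
$$
I(s)=\iint\varphi(\xi+\eta)\,p^{(s-N)}(\xi)\,p'^{(l-N)}(\eta)\,d\xi\,d\eta .
$$
Both $p$ and $p'$ are divisible by $[e]$. So \eqref{conv} and dominated
convergence show that $I(s)\to I(k)$ as $s$ increases to $k$. For $s<k$
Lemma \ref{bochner} applies, and
$\int|y|^{-s-l}\varphi(y)\,dy=\sigma_N/\sigma_{k-s}$. Hence
$$
I(s)=\frac{\sigma_{N-s}\,\sigma_k}{\sigma_s\,\sigma_l}\,
\frac{\sigma_N}{\sigma_{k-s}}\;(\cF_sp)\wedge(\cF_lp').
$$
For elements of complementary degrees the product of the extensions to
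$S$ is constant, so it equals its mean. The orthogonality of spherical
harmonics thus gives $\Pi_ip\wedge\Pi_jp'=0$ for $i\ne j$, and
$$
(\cF_sp)\wedge(\cF_lp')=(\cF_l\cF_sp)\wedge p'
=p\wedge p'-(k-s)(\cH_kp)\wedge p'+O((k-s)^2).
$$
But $p\wedge p'=0$ since $[e]^2=0$. By \eqref{sigma} we get
$I(k)=-\sigma_N(\cH_kp)\wedge p'$, which proves \eqref{top}.
\end{proof}

Applying \eqref{top} and \eqref{coarea} to two flat cubes in $M=V$, we
obtain the mean value \eqref{meansine}.

\begin{coro}\label{poincare}
For real subspaces $E,F\subset V$ of dimensions $k$ and $N-k$, with
$0<k<N$,
$$
\int_G|\Sin(E,gF)|\,dg\;[V]
=-\frac{\sigma_k\sigma_{N-k}}{\sigma_N}\,
\big(\cH_k\langle E\rangle\big)\wedge\langle F\rangle .
$$
\end{coro}

\begin{rema}
Let $R\in\cD$ be the curvature tensor of $M$, that is, the
$SL_2(\bR)$-invariant element for which $(R,[P])$ is the sectional
curvature of the plane $P$. The Gauss--Bonnet theorem for polyhedra
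\cite{AW,AT} reads
$$
\chi(K)[V]=\sum_j\frac{R^j}{(2\pi)^j\,j!}\wedge\CC_{N-2j}(K,M).
$$
Theorem \ref{T1} therefore also evaluates
$\int_{\bar G}\chi(K\cap gL)\,dg$, which is the principal kinematic
formula of $M$.
\end{rema}

\section{Explicit formulas for the groups $U(n,\bK)$}

Let $V=\bK^n$ with scalars acting on the right, $N=an$, $G=U(n,\bK)$,
and let $e$ be the first basis vector. Then $H=U(n-1,\bK)$, and
$V\otimes\bR^2$ is the space of $n\times2$ matrices over $\bK$. We
identify the space $\bK^2$ of row vectors with the first row, so that
$\Lambda(\bK^2)\subset\Lambda^H$.

\subsection{An orthonormal basis of the invariants}
Let $J=\{x\in M_{2,2}(\bK):x^*=-x\}$, acting on $\bK^2$ from the right,
with the inner product $(x,y)=\frac12\tr_\bR(xy^*)$. Its
complexification is the Jordan triple of skew $2\times2$, of all
$2\times2$, or of symmetric $4\times4$ complex matrices for
$\bK=\bR,\bC,\bH$ respectively, and it has rank $a$. Give the symmetric
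algebra $\cP$ of $J$ the Fischer inner product, for which
$(\exp x,\exp y)=e^{(x,y)}$. It has the orthogonal Hua--Schmid
decomposition $\cP=\bigoplus\cP_\mu$ over the partitions $\mu$ with at
most $a$ parts, where $\cP_\mu$ has degree $|\mu|$. The
Faraut--Kor\'anyi formula \cite{FK} states that
\begin{equation}\label{FKf}
\begin{gathered}
\det\nolimits_\bR(I+xy^*)^{\frac{n-1}2}
=\sum_\mu c_\mu\,\big((\exp x)_\mu,(\exp y)_\mu\big),\\
c_\mu=\prod_{i=1}^a\prod_{j=1}^{\mu_i}\Big(n-j+\frac2a(i-1)\Big).
\end{gathered}
\end{equation}
Note that $c_\mu>0$ if $\mu_1<n$, and $c_\mu=0$ otherwise.

For $x\in J$ put $w(x)=\frac12\sum_if_i\wedge f_ix\in\Lambda^2(\bK^2)$,
where $\{f_i\}$ is the standard real basis of $\bK^2$. Let $Z(x)$ be
the sum of the copies of $w(x)$ in the rows $2,\dots,n$, and let
$$
W(x)=Z(x)+w(x).
$$
Then $Z(x)$ is $H$-invariant and $W(x)$ is $G$-invariant. Both $Z$ and
$W$ extend to algebra homomorphisms $\cP\to\Lambda$.

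\begin{prop}\label{inv}
Let $\{p_{\mu,i}\}$ be an orthonormal basis of $\cP_\mu$ and $\{f_I\}$
the monomial basis of $\Lambda(\bK^2)$. Then $Z(\cP_\mu)=0$ for
$\mu_1\ge n$, and the elements
\begin{equation}\label{basis}
c_\mu^{-1/2}\,f_I\,Z(p_{\mu,i}),\qquad\mu_1<n,
\end{equation}
form an orthonormal basis of $\Lambda^H$.
\end{prop}

\begin{proof}
We have $\Lambda^H=\Lambda(\bK^2)\otimes\Lambda(M_{n-1,2}(\bK))^H$. By
\cite[Theorem 2]{Ho} the second factor is generated by its elements of
degree two. These correspond to the skew maps commuting with $H$, which
are the right multiplications by elements of $J$. So the second factor
is $Z(\cP)$.

The coefficients of $\exp w(x)$ are the Pfaffians of the principal
submatrices of $x$, regarded as a real skew matrix. The Pfaffian
summation formula gives
$(\exp w(x),\exp w(y))=\det_\bR(I+xy^*)^{1/2}$. Taking the product over
the $n-1$ rows, we see that $(\exp Z(x),\exp Z(y))$ equals \eqref{FKf}.
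The homogeneous parts of the elements $\exp x$ span $\cP$. Hence
$(Z(p),Z(p'))=c_\mu(p,p')$ for $p\in\cP_\mu$ and $p'\in\cP$, and the
proposition follows.
\end{proof}

\subsection{The transform $\cF_s$ and the kinematic constants}
Since $Z(x)=W(x)-w(x)$, every element of $\cD$ expands into terms
\begin{equation}\label{monomial}
f=b_1\cdots b_{2i}\,W(p),\qquad b_r\in\bK^2,\quad p\in\cP,\quad 0\le i\le a .
\end{equation}
For such a term put
\begin{equation}\label{Delta}
\Delta f=2\sum_{r<r'}(-1)^{r+r'-1}\,
b_1\cdots\widehat{b_r}\cdots\widehat{b_{r'}}\cdots b_{2i}\;
W(b_r^*b_{r'}-b_{r'}^*b_r)\,W(p),
\end{equation}
where the hats mark omitted factors and $b^*b'$ is a matrix product.
This is a sum of terms \eqref{monomial} with $i-1$ in place of $i$.

\begin{prop}\label{expl}
For $f$ as in \eqref{monomial} and $0<s<N$,
\begin{equation}\label{Fexpl}
\cF_sf=\frac1{(\frac{N-s}2)_i}\sum_{l=0}^i
\frac{(-1)^{i-l}(\frac s2)_{i-l}}{4^l\,l!}\,\Delta^lf .
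\end{equation}
Moreover $\Pi_j=0$ for $j>a$.
\end{prop}

\begin{proof}
The function $\tilde f$ is the restriction to $S$ of the homogeneous
polynomial $P(\xi)=(\xi b_1)\cdots(\xi b_{2i})W(p)$ of degree
$2i\le2a$. This gives the last claim.

Let $q$ run over a real orthonormal basis of $\bK$. The bivector
$u\wedge v$ corresponds to the skew map $z\mapsto(z,u)v-(z,v)u$, and
$w(x)$ corresponds to $z\mapsto zx$. Since
$\sum_q(z,qb)\,qb'=zb^*b'$, we get
$\sum_q(qb)\wedge(qb')=w(b^*b'-b'^*b)$. Summing over the rows gives
\begin{equation}\label{contr}
\sum_m(e_mb)\wedge(e_mb')=W(b^*b'-b'^*b)
\end{equation}
for a real orthonormal basis $\{e_m\}$ of $V$. So \eqref{Delta}
describes the Euclidean Laplacian of $P$.

The Fourier transform of $\psi=Pe^{-\pi|\xi|^2}$ is
$$
\sum_{l=0}^i\frac{(-1)^{i-l}}{(4\pi)^l\,l!}\,(\Delta^lP)(y)\,e^{-\pi|y|^2}.
$$
Formula \eqref{mellin} holds for $f$ and this $\psi$, with $j=i$. Hence
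the Fourier transform of $f^{(s-N)}$ is
$$
\sum_{l=0}^i\frac{(-1)^{i-l}}{(4\pi)^l\,l!}\,
\frac{\sigma_{N-s+2i}}{\sigma_{s+2i-2l}}\,(\Delta^lf)^{(-s)} .
$$
Comparison with Lemma \ref{bochner}, using \eqref{sigma}, gives
\eqref{Fexpl}.
\end{proof}

The isotropy group of $\bH P^n$ and $\bH H^n$ is $Sp(n)Sp(1)$. A
function equivariant under a group containing $Sp(n)$ is
$Sp(n)$-equivariant. So for such a group $\cD$ is a subalgebra of the
one just described, and $\cF_s$ is the restriction of \eqref{Fexpl}.

Let $\{p_\alpha\}$ consist of $1$ and the even elements \eqref{basis}
divisible by $[e]$. For $p_\alpha\in\Lambda^{2k}$ put
$\Phi_\alpha=(p_\alpha,\CC_k)$. These curvature measures form a spanning
set, and $\sum_k\CC_k=\sum_\alpha\Phi_\alpha p_\alpha$. Theorem
\ref{T1} now takes the following form.

\begin{coro}\label{const}
Let $M$ be the affine, projective or hyperbolic $n$-space over $\bK$.
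Let $p_\alpha,p_\beta,p_\gamma$ have degrees $2k,2l,2m$. Then
\eqref{kin} holds for polyhedra with $c^\gamma_{\alpha\beta}=0$ unless
$m=k+l$, and in that case
$$
c^\gamma_{\alpha\beta}=
\begin{cases}
(p_\gamma,\,p_\alpha\wedge p_\beta),&kl=0,\\[4pt]
\dfrac{\sigma_{N-k}\sigma_{N-l}}{\sigma_N\sigma_{N-m}}\,
\big(p_\gamma,\,\cF_{N-m}(\cF_kp_\alpha\wedge\cF_lp_\beta)\big),
&kl>0,\ m<N,\\[10pt]
-\dfrac{\sigma_k\sigma_l}{\sigma_N}\,\dfrac d{ds}\Big|_{s=k}
\big(p_\gamma,\,\cF_sp_\alpha\wedge\cF_lp_\beta\big),&kl>0,\ m=N,
\end{cases}
$$
where $\cF_s$ is given by \eqref{Fexpl}.
\end{coro}

\begin{rema}
We compare with two known cases. For $\bK=\bR$ the space $J$ is a line.
Normalize its generator so that $W=Z+[e]$. Then $\CC_k$ is a multiple
of $[e]W^{k-1}$, and \eqref{Fexpl} gives
$\cF_k([e]W^{k-1})=Z^k/(N-k)$. For a convex polyhedron in $\bR^N$ one
finds
$$
\EE_k=\frac{(N-k)!\,\omega_{N-k}}{N!\,\omega_N}\,V_{N-k}\,Z^k,
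$$
where $V_j$ is the intrinsic volume and $\omega_j=\sigma_j/j$. So
\eqref{low} is the classical formula in the normalization of \cite{N}.

Next let $G=Sp(2)$ and let $E,F$ be quaternionic lines. Then
$\Pi_j\langle E\rangle\wedge\langle F\rangle=a_j[V]$, where the $a_j$
are the coefficients of $\sin^8$ in the spherical polynomials of
$\bH P^1$. By \cite[Theorem 4.3]{Z} the numbers $7a_j$ are
$1,-\frac52,\frac73,-1,\frac16$. The eigenvalues of $\cH_4$ are
$0,\frac12,\frac56,\frac{13}{12},\frac{77}{60}$, and
$\sigma_4^2/\sigma_8=12$. Corollary \ref{poincare} gives $\frac3{10}$,
which is indeed the mean of $\sin^4$ on $\bH P^1$.
\end{rema}

\section{The algebra of $Sp(n)$-invariant valuations}

In this section $M=V$. The elements of $\Val^G=\bigoplus_k\Val^G_k$ are
even, since $-I\in G$. We use three known facts. First, an even
valuation of degree $k$ is determined by its Klain function, whose
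value at a $k$-plane $F$ is the value of the valuation on a unit cube
in $F$ \cite{Kl}. Second, by \cite{A,AB} the space $\Val_k^G$ is
spanned by the valuations
$$
\mu_E(K)=\int_G\vol_k(P_{gE}K)\,dg,\qquad\dim E=k,
$$
where $P_E$ is the orthogonal projection. The Klain function of $\mu_E$
is $\int_G|\Cos(gE,F)|\,dg$. Third, the Alesker product commutes with
restriction to subspaces and satisfies \cite{A,BF1}
\begin{equation}\label{product}
\mu_E\cdot\mu_{E'}=\int_G|\Sin(E,gE')|\,\mu_{E+gE'}\,dg .
\end{equation}

\subsection{Valuations as closed double forms}
The result of this subsection is a form of the convolution theorem of
\cite{BF1}, adapted to our notation. For $A=1,2$ let $v^A$ denote $v'$
and $v''$ respectively. On $\Lambda$-valued functions of
$y\in V\setminus0$ let $d^A=\sum_me_m^A\partial_m$, and let $\iota^A$ be
the contraction with $y^A$. A function is called horizontal if both
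$\iota^A$ kill it. The operator $\iota^Ad^A+d^A\iota^A$ multiplies by
the degree of homogeneity plus the degree in the $A$-th copy of $V$.
For $A\ne B$ the operator $\iota^Ad^B+d^B\iota^A$ belongs to
$\mathfrak{sl}_2(\bR)$.

It follows that $d^A\tau^{(-k)}$ is horizontal for $\tau\in\cB_k$, and
that $d^1d^2b^{(2-k)}$ is horizontal for $b\in\cB_{k-1}$. Put
$$
\cV_k=\{\tau\in\cB_k:\ d^1\tau^{(-k)}=d^2\tau^{(-k)}=0\},\qquad
\cQ b=(d^1d^2b^{(2-k)})(e).
$$
Since $d^1d^2$ commutes with $SL_2(\bR)$, the operator $\cQ$ maps
$\cB_{k-1}$ into $\cV_k$.

\begin{prop}\label{val}
For $0<k<N$ we have $\cV_k=\cQ\cB_{k-1}$. There are linear isomorphisms
$\cV_k\to\Val_k^G$ which take the exterior product to the Alesker
product in total degree less than $N$. The image of $\cQ b$ has the
Klain function
\begin{equation}\label{klQ}
F\mapsto\int_{S\cap F}\big([u]\tilde b(u),[F]\big)\,du
=\sigma_k\big([e]b,\langle F\rangle\big).
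\end{equation}
\end{prop}

\begin{proof}
For $\dim E=k$ put
$\tau_E=\frac{\sigma_{N-k}}{\sigma_N}\cF_k\langle E\rangle$. The measure
$T$ of an open unit cube in $E^\perp$ is the mean over $G$ of $[gE]$
times the Lebesgue measure of $gE$. By \eqref{That}, $\tau_E^{(-k)}dy$
is the mean of $[gE]$ times the Lebesgue measure of $gE^\perp$. Thus
$\tau_E\in\cV_k$. By \eqref{low} and \eqref{coarea}, applied to cubes,
the $\tau_E$ satisfy the relations \eqref{product} in total degree less
than $N$. Let $r_k$ be the dimension of the span of the $\tau_E$, which
is also that of the span of the $\langle E\rangle$.

For $\tau\in\cV_k$, a $k$-plane $F$ and $0\ne w\in F^\perp$, put
$$
\Kl_\tau(F)=\int_{w+F}\big(\tau^{(-k)}(y),[F]\big)\,dy .
$$
Contracting $\tau^{(-k)}$ with the second copy of $F$ gives a closed
$k$-form, which is the pull-back of a form on $S$. Up to a fixed sign,
$\Kl_\tau(F)$ is its integral over the hemisphere with boundary
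$S\cap F$ and pole $w/|w|$. This does not depend on $w$, by Stokes'
theorem if $k<N-1$ and by evenness if $k=N-1$. We need four properties
of $\Kl$.

(a) \emph{The map $\tau\mapsto\Kl_\tau$ is injective.} Let $F^+$ have
dimension $k+1$, and put $f(u)=(\tilde\tau(u),[F^+\cap u^\perp])$ for
$u\in S\cap F^+$. For $w\in S\cap F^+$ radial projection gives
$$
\Kl_\tau(F^+\cap w^\perp)=\frac12\int_{S\cap F^+}|(u,w)|\,f(u)\,du .
$$
This cosine transform is injective on even functions. So $\Kl_\tau=0$
implies $(\tau,[E])=0$ for all $E\subset e^\perp$, and $\tau=0$.

(b) \emph{$\Kl_{\tau_E}$ is the Klain function of $\mu_E$.} Averaging
over $w$ with a Gaussian weight gives
\begin{equation}\label{klG}
\Kl_\tau(F)=\int_V\big(\tau^{(-k)}(y),[F]\big)\,e^{-\pi|P_{F^\perp}y|^2}dy .
\end{equation}
The integral of the Gaussian factor over $gE^\perp$ is
$|\Cos(gE,F)|^{-1}$, so (b) follows from \eqref{cossin}.

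(c) \emph{$\Kl_\tau(F)$ depends linearly on $\tau_{F^\perp}$.} Write
the Gaussian factor in \eqref{klG} as $\int_Fe^{-\pi|y-y'|^2}dy'$,
replace $F$ by $gF$ and average over $G$. We get
$$
\Kl_\tau(F)[V]=\iint\tau^{(-k)}(y)\wedge\tau_{F^\perp}^{(k-N)}(y')\,
e^{-\pi|y-y'|^2}\,dy\,dy' .
$$
Fubini's theorem applies by \eqref{conv}, since horizontality gives
$|(\tilde\tau(u),[F])|\le|\tau|\sin^2\angle(u,y')$ for $y'\in F$.

(d) \emph{$\Kl_{\cQ b}$ is given by \eqref{klQ}.} Choose the basis so
that $e_1,\dots,e_k$ span $F$. The integrand of $\Kl_{\cQ b}(F)$ is
$\sum_{i,j\le k}\partial_i\partial_j\phi_{ij}$, where
$\phi_{ij}=(e_i'e_j''b^{(2-k)},[F])$. Apply the divergence theorem on
large balls in $w+F$ and use homogeneity. The integral becomes the flux
of the field $(\sum_j\partial_j\phi_{ij})_i$ through $S\cap F$. On $F$
we have $\phi_{ij}=\phi\,y_iy_j$, where $\phi$ is homogeneous of degree
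$-k$ and equals $([u]\tilde b(u),[F])$ on $S\cap F$. Thus
$\sum_j\partial_j\phi_{ij}=\phi\,y_i$, which gives \eqref{klQ}.

By (a) and (c) we have $r_k\le\dim\cV_k\le r_{N-k}$ for all $k$. So
equality holds, and the $\tau_E$ span $\cV_k$. By (a) and (b) the map
$\tau_E\mapsto\mu_E$ is a well defined isomorphism, and it is
multiplicative by \eqref{product}. Finally
$\langle F\rangle\in[e]\cB_{k-1}$, so (d) shows that $\cQ$ has rank at
least $r_k$. Hence $\cQ$ is onto.
\end{proof}

\subsection{Generators and relations}
Now let $G=Sp(n)$ and $N=4n$. Let $\epsilon$ be the skew $2\times2$
matrix with $\epsilon^{12}=1$. Let $\sA$ be the free supercommutative
real algebra on even generators $t$ and $z_q^{AB}=z_q^{BA}$ of degree
$1$ and odd generators $\beta_q^A$ of degree $\frac12$, where $q=1,2,3$
and $A,B=1,2$. The group $SL_2(\bR)$ acts on the upper indices. Define
odd derivations by
\begin{equation}\label{D}
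D^At=0,\qquad D^A\beta_q^B=z_q^{AB},\qquad
D^Az_q^{BC}=-t\big(\epsilon^{AB}\beta_q^C+\epsilon^{AC}\beta_q^B\big),
\end{equation}
and put
$$
\sB=\sA^{SL_2},\qquad \sV=\{b\in\sB:D^1b=D^2b=0\},\qquad \cQ=t+D^1D^2 .
$$
For $t=1$ the $D^A$ generate the Lie superalgebra
$\mathfrak{osp}(1|2)$, acting on three copies of its adjoint
representation.

Let $\bi_1,\bi_2,\bi_3$ be the imaginary units and $E_{AB}$ the matrix
units. Embed $J$ in $\sA$ by
\begin{equation}\label{JinA}
\epsilon\mapsto t-\sum_q\beta^1_q\beta^2_q,\qquad
\bi_p(E_{AB}+E_{BA})\mapsto
z_p^{AB}+\beta_q^A\beta_r^B+\beta_q^B\beta_r^A,
\end{equation}
where $(p,q,r)$ is a cyclic permutation of $(1,2,3)$. Then
$\sA=\Lambda[\beta]\otimes\cP$, and we set
$$
\sI_n=\Lambda[\beta]\otimes\bigoplus_{\mu_1\ge n}\cP_\mu .
$$

\begin{theo}\label{rel}
We have $\sV=\bR\oplus\cQ\sB$. There is a surjective homomorphism of
graded algebras $\sV\to\Val^{Sp(n)}$. Its kernel in degree $k$ is
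$\sV_k\cap\sI_n$ if $k<4n$, it is $\cQ(\sB_{k-1}\cap\sI_n)$ if $k=4n$,
and it is $\sV_k$ if $k>4n$.
\end{theo}

\begin{proof}
Put $\gamma=\sum_m[e_m]$ and $\omega_q^{AB}=\sum_me_m^A(e_m\bi_q)^B$.
Represent the generators of $\sA$ by the following equivariant
functions of $y\in S$:
$$
t=\gamma-[y],\qquad\beta_q^A=(y\bi_q)^A,\qquad
z_q^{AB}=\omega_q^{AB}-y^A\beta_q^B-y^B\beta_q^A .
$$
They are horizontal. Evaluation at $e$ gives an $SL_2(\bR)$-equivariant
homomorphism $\mathrm{ev}_n:\sA\to\Lambda(e^\perp\otimes\bR^2)^H$. By
\eqref{contr} it sends the image of $x\in J$ under \eqref{JinA} to
$Z(x)$. By Proposition \ref{inv} it is surjective with kernel $\sI_n$.
In particular it maps $\sB_k$ onto $\cB_k$, and it is injective in
degrees less than $n$.

Taking the horizontal part, that is, setting $y^1=y^2=0$ in $\Lambda$,
is an algebra homomorphism. So the horizontal part of $d^A$ is an odd
derivation on horizontal functions on $S$, independent of their
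extension off $S$. From $d^Ay^B=\epsilon^{AB}\gamma$ and
$d^A(y\bi_q)^B=\omega_q^{AB}$ we see that it acts on the generators by
\eqref{D}. For $\tau\in\cB_k$ the function $d^A\tau^{(-k)}$ is already
horizontal, so it equals $D^A\tau$ on $S$. Hence
$\mathrm{ev}_n(\sV_k)\subset\cV_k$. Also $b^{(2-k)}=|y|\,b^{(1-k)}$, and
$d^1d^2|y|=t$ on $S$. So $\mathrm{ev}_n$ intertwines the two operators
called $\cQ$.

Proposition \ref{val} for large $n$ now gives $\sV_k=\cQ\sB_{k-1}$ for
$k\ge1$. For any $n$ it then gives surjections
$\sV_k\to\Val_k^{Sp(n)}$, $k<4n$, with kernels $\sV_k\cap\sI_n$. By
\eqref{klQ} they commute with restriction from $\bH^{n+1}$ to $\bH^n$.
In an arbitrary degree we define the map by passing to a larger $n$ and
restricting. This is an algebra homomorphism, and it vanishes in
degrees above $4n$. By \eqref{klQ} with $F=\bH^n$, it sends
$\cQ b\in\sV_{4n}$ to $\sigma_N(\mathrm{ev}_nb,[e^\perp])\vol_N$. Since
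$\cB_{N-1}=\bR[e^\perp]$, the assertions in degree $4n$ follow.
\end{proof}

To describe $\sV$, regard $z_q$ as a symmetric matrix and $\beta_q$ as
a column. Let $\eta_q$ be the column of the odd derivations
$\partial/\partial\beta_q^A$. Put $X_q=\epsilon z_q$, which is a
traceless matrix, and $\theta=\prod_q\beta^1_q\beta^2_q$. For a
$2\times2$ matrix $X$ over $\bR[z]$ write
$$
\langle p,X,q\rangle=(\eta_p^T\epsilon X\eta_q)\,\theta .
$$
By \eqref{D}, the elements $t=\cQ1$ and
$$
s_{pq}=\tfrac12\cQ(\beta_p^T\epsilon\beta_q)
=\tfrac12\tr(X_pX_q)-t\,\beta_p^T\epsilon\beta_q
$$
belong to $\sV$, and $s_{pq}=s_{qp}$.

\begin{theo}\label{free}
The algebra $\sV$ is a free module over the polynomial ring
$\bR[t,s_{pq}]$ in seven variables. A basis consists of
\begin{enumerate}
\item the element $1$;
\item $u=\cQ(\beta_1^T\epsilon z_2\epsilon\beta_3)$ and the six elements
$\cQ\langle p,I,q\rangle$, $p\le q$, of degree $3$;
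\item $v=\cQ\theta$ and six of the elements
$\cQ\langle p,X_r,q\rangle$, $p<q$, of degree $4$;
\item the product $uv$, of degree $7$.
\end{enumerate}
\end{theo}

\begin{proof}
The element $t$ is not a zero divisor, and $\sV\cap t\sB=t\sV$. It is
therefore enough to prove the statement modulo $t$, and we set $t=0$.
Then $(D^1,D^2)^T=\sum_qz_q\eta_q$. These two operators are
$\bR[z]$-linear, anticommute and have square zero. Write
$\sB=\bigoplus\sB^{(i)}$ according to the degree $i=0,2,4,6$ in
$\beta$. The operator $\cQ=D^1D^2$ lowers $i$ by $2$, so by Theorem
\ref{rel}
$$
\sV/t\sV=(\bR+\cQ\sB^{(2)})\oplus\cQ\sB^{(4)}\oplus\cQ\sB^{(6)} .
$$

We use the invariant theory of three traceless $2\times2$ matrices
\cite{P}. We have $X_pX_q+X_qX_p=2s_{pq}I$. The $s_{pq}$ are
algebraically independent, and $\sB^{(0)}$ is free over $\bR[s]$ on $1$
and $\tr(X_1X_2X_3)$. The equivariant matrix valued polynomials are
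spanned over $\bR[s]$ by $I$, $X_p$, $X_pX_q$ and $X_1X_2X_3$.

Direct computation gives $u=\tr(X_1X_2X_3)$. So the first summand is
$\sB^{(0)}$, with basis $1,u$. Since $\sB^{(6)}=\sB^{(0)}\theta$ and
$v\ne0$, the last summand has basis $v,uv$.

It remains to treat $\cQ\sB^{(4)}$. The space $\sB^{(4)}$ is spanned by
the $\langle p,X,q\rangle$ with $X$ equivariant. This symbol is
symmetric in $p,q$ if $X$ is scalar, and skew if $X$ is traceless.
Since $\sum_qX_q\eta_q=\epsilon(D^1,D^2)^T$, we have
\begin{equation}\label{koszul}
\cQ\sum_q\langle p,XX_q,q\rangle=0 .
\end{equation}
Write $\equiv$ for equality modulo $\ker\cQ+\sum s_{pq}\sB^{(4)}$. In
this quotient the $X_q$ anticommute, $X_pX_q$ is traceless and
$X_1X_2X_3$ is scalar. We apply \eqref{koszul} with three choices of
$X$.

Taking for $X$ a product of two distinct $X_r$ gives
$\langle p,X_1X_2X_3,q\rangle\equiv0$ for all $p,q$. Next take $X=X_r$.
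For $p\ne r$ we get $\langle p,X_rX_q,q\rangle\equiv0$, where $q$ is
the third index. For $p=r$ we get three relations among the symmetric
quantities $a_{pq}=\langle p,X_pX_q,q\rangle$, namely
$$
a_{12}+a_{13}\equiv a_{12}+a_{23}\equiv a_{13}+a_{23}\equiv0 .
$$
Hence all terms quadratic in $z$ vanish as well. Finally $X=I$ gives
three independent relations among the nine symbols
$\langle p,X_r,q\rangle$, $p<q$. By the graded Nakayama lemma,
$\cQ\sB^{(4)}$ is generated over $\bR[s]$ by the six elements
$\cQ\langle p,I,q\rangle$ and six of the $\cQ\langle p,X_r,q\rangle$.

At a generic point $z$ the matrices $I,X_1,X_2,X_3$ span all $2\times2$
matrices, so the values of $\sB^{(4)}$ span $\Lambda^4[\beta]$. There
$D^1$ and $D^2$ are independent contractions on a space of dimension
six, so $D^1D^2:\Lambda^4[\beta]\to\Lambda^2[\beta]$ has rank $6$. Thus
$\cQ\sB^{(4)}$ has rank at least $6$ over $\sB^{(0)}$, and at least
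$12$ over $\bR[s]$. The twelve generators are therefore a basis.
\end{proof}

\begin{rema}
The Hilbert series of $\sV$ is
$$
\frac{1+7x^3+7x^4+x^7}{(1-x)(1-x^2)^6}
=1+x+7x^2+14x^3+42x^4+84x^5+\cdots,
$$
in agreement with the stable dimensions that Bernig \cite{B1} found by
character computations. The algebras for $Sp(n)Sp(1)$ and $Sp(n)U(1)$
are obtained by taking invariants of $SO(3)$ and $SO(2)$ acting on the
index $q$. With one imaginary unit in place of three, the same
construction gives $\sV=\bR[t,s]$, the polynomial ring of Fu
\cite{Fu2}. Over $\bH$ the stable algebra is not even reduced: the
element $v$ lies in the ideal generated by the $\beta_q^A$, so it is
nilpotent.
\end{rema}

\end{document}
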